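\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,mathrsfs}

\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lma}{Lemma}[section]
\newtheorem{Rm}{Remark}[section]

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bp}{\vec{\Phi}}
\newcommand{\bn}{\vec{n}}
\newcommand{\bE}{\vec{E}}
\newcommand{\bV}{\vec{V}}
\newcommand{\bY}{\vec{Y}}
\newcommand{\db}{\bar\partial}
\newcommand{\dv}{\,d\mathrm{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\pf}{\noindent\textbf{Proof. }}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

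\begin{document}

\title{Formation of Branch Points along the Willmore Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:} {\it For every odd integer $\theta_0\ge3$, we construct smooth immersed spheres in $\R^3$ whose Willmore flow creates a branch point of order $\theta_0$ in finite time. No neck is pinched: the limit is again a sphere, and the singularity model is Enneper's minimal surface with an end of multiplicity $\theta_0$. The initial energy may be taken arbitrarily close to $4\pi\theta_0$, which is optimal. The proof uses the spinor representation, in which the Willmore energy is a smooth function on a Banach manifold containing the branched spheres as a hypersurface.}

\medskip
\noindent{\it Math. Class.} 53E40, 53A30, 53C42, 35B44, 49Q10.

\section{Overview}

Let $\bp$ be an immersion of a closed surface into $\R^3$, with unit normal $\bn$, second fundamental form $A$, Gauss curvature $K$, and mean curvature $H$ (the average of the principal curvatures). Its Willmore energy is
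\[
W(\bp)\,:=\,\int H^2\dv\,.
\]
The {\it Willmore flow} is the $L^2$-gradient flow of this energy:
\be\label{flow}
\partial_t\bp\,=\,-\,\cW\,\bn\,,\qquad \cW:=\Delta_gH+2H(H^2-K)\,.
\ee
Every smooth initial immersion generates a unique smooth solution on a maximal interval $[0,T)$, along which $\frac{d}{dt}W=-\|\cW\|^2_{L^2}$.

Kuwert and Sch\"atzle \cite{KS1,KS2,KS3} proved that the flow can break down only by concentration of curvature, that its blow-ups are Willmore surfaces, and that spheres of energy at most $8\pi$ flow to round spheres. After an inversion, the ends of a blow-up become point singularities, and an end of multiplicity $\theta_0$ becomes a {\it branch point of order} $\theta_0$: in a conformal coordinate,
\be\label{branch}
|\nabla\bp(z)|\,\simeq\,|z|^{\theta_0-1}\,.
\ee
This is one of the motivations for the analysis of branched Willmore surfaces by Bernard and Rivi\`ere \cite{BR} and by Lamm and Nguyen \cite{LN}. Branch points are also one of the possible outcomes of a breakdown in the parametric theory of Palmurella and Rivi\`ere \cite{PR}; see the survey \cite{LMR}.

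These works do not decide whether the flow ever creates such a point. The singular flows of \cite{Bl,DMSS,MBS}, the first of which was suggested by the computations in \cite{MaS}, are detected by topological obstructions. This gives no information on the singular time, and the existence of finite-time singularities is recorded as open in \cite{MBS}. Moreover, the singularity model found in \cite{MBS} is the catenoid, whose ends have multiplicity one. We show here that branch points do form, in finite time, and with every order allowed in $\R^3$.

\medskip
We identify $S^2$ with $\C\cup\{\infty\}$ and $\R^3$ with $\C\times\R$, and we write $\bp=(X,Z)$. Throughout the paper,
\[
m\ge1\,,\qquad\theta_0:=2m+1\,,\qquad\zeta:=e^{2\pi i/(m+1)}\,.
\]
A map $\bp$ is called {\it symmetric} if
\[
\bp(\zeta z)=\big(\bar\zeta X(z),Z(z)\big)\qquad\text{and}\qquad\bp(\bar z)=\big(\overline{X(z)},Z(z)\big)\,.
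\]
For $m=1$, this amounts to two orthogonal mirror symmetries. The flow preserves symmetry, by uniqueness. The basic example is {\it Enneper's surface of order $m$},
\be\label{enneper}
\bE_{a,b}(w)\,:=\,\Big(\frac{a^2}{\theta_0}\,w^{\theta_0}-b^2\,\bar w\;,\;\frac{2ab}{m+1}\,\Re\,w^{m+1}\Big)\,,\qquad a,b>0\,.
\ee
It is a complete minimal immersion of $\C$ with $\int|A|^2\dv=8\pi m$ and a single end, of multiplicity $\theta_0$.

Our main result is the following.

\begin{Th}\label{Th1}
Let $\theta_0\ge3$ be odd. There is a constant $C$ such that, for every $\eta>0$, there is a non-empty $C^\infty$-open set of symmetric immersions $\bp_0:S^2\to\R^3$ with
\[
4\pi\theta_0\,<\,W(\bp_0)\,<\,4\pi\theta_0+\eta\,,
\]
whose Willmore flows $\bp_t$ have the following properties.
\begin{itemize}
\item[(i)] The maximal time is finite: $\,T\le C\big(W(\bp_0)-4\pi\theta_0\big)$.
\item[(ii)] As $t\nearrow T$, the area measures of $\bp_t$ converge in $\R^3$. Every sequence $t_j\nearrow T$ has a subsequence along which conformal reparametrizations of $\bp_{t_j}$ converge, uniformly on $S^2$ and weakly in $W^{2,2}_{loc}(S^2\setminus\{0\})$, to a map $\bp_T$. This map is a $W^{2,2}_{loc}$ conformal immersion of $S^2\setminus\{0\}$, and it has a branch point of order exactly $\theta_0$ at $z=0$.
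\end{itemize}
\end{Th}

The singularity model can be identified as well. The notion of blow-up is that of \cite{KS1}, recalled in (F5) of the Appendix.

\begin{Prop}\label{Th2}
For the flows of Theorem \ref{Th1}, every non-flat component of every blow-up at time $T$ is similar to Enneper's surface of order $m=(\theta_0-1)/2$.
\end{Prop}

\begin{Rm}
The energy level is optimal. A sphere with a branch point of order $\theta_0$ has energy at least $4\pi\theta_0$ by the Li-Yau inequality, and the energy decreases along the flow. The restriction to odd orders is also necessary. A conformal immersion of a disk into $\R^3$ has a single-valued spinor, and this property passes to the limit on annuli. Near a branch point of order $\theta_0$, the spinor behaves like $z^{(\theta_0-1)/2}$.
\end{Rm}

\begin{Rm}
Openness in Theorem \ref{Th1} is meant within the symmetric class. We make no claim about non-symmetric perturbations.
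\end{Rm}

The proof takes place near an inverted Enneper surface $\bp_*$, a sphere of energy $4\pi\theta_0$ with one branch point. Its mean curvature has a pole of order $m+1$ there. For $m=1$, this pole is the ``spinning'' term in the expansion of \cite{BR}. Michelat and Rivi\`ere \cite{MR} showed that such poles prevent certain branched surfaces from being limits of Willmore immersions; see also Marque \cite{Ma} on Enneper bubbles in the stationary problem. Here the pole drives the flow. The surface $\bp_*$ minimizes the energy among spheres with a branch point of order $\theta_0$, but the energy changes at first order when the branch point is opened up. Consequently, on one side of the set of branched spheres, both $W-4\pi\theta_0\ge0$ and $\|\cW\|_{L^2}\ge\kappa>0$ hold. A smooth flow cannot cross that set, and we show that it cannot move far from $\bp_*$. It must therefore stop.

Several tools come from earlier work. For the spinor representation, see \cite{KuS,Ta}; square-integrable potentials were used by Schmidt \cite{Sc}. Lemma \ref{dual} is a form of the known fact that isothermic surfaces are the singular points of the conformality constraint \cite{BPP}. A first-order change of energy under gluing is also the mechanism behind the inequality of Bauer and Kuwert \cite{BK}.

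\section{Proof of Theorems}

\subsection{Fundamental Results and Reformulation}

Let $\psi=(\psi_1,\psi_2)$ be a pair of sections of the spin bundle of $S^2$, and let $U$ be a real half-density. In the chart $w=1/z$, they are represented by $i\psi/w$ and $U/|w|^2$. Consider the Dirac equation
\be\label{dirac}
D_U\psi\,:=\,\db\psi-U\psi^\dagger\,=\,0\,,\qquad\psi^\dagger:=(\overline{\psi_2},-\overline{\psi_1})\,.
\ee
If it holds, the relations
\be\label{rep}
\partial X=\psi_1^2\,,\qquad\partial\overline X=-\psi_2^2\,,\qquad\partial Z=\psi_1\psi_2
\ee
define a weakly conformal map $\bp=(X,Z)$. Its metric $e^{2\lambda}|dz|^2$, mean curvature and energy are given by
\be\label{dict}
e^\lambda=|\psi|^2\,,\qquad U=\tfrac12\,He^\lambda\,,\qquad W=4\int U^2\,dx\,.
\ee
Conversely, every smooth conformal immersion of $S^2$ or of $\C$ arises from a smooth solution without zeros, and $\psi$ is unique up to sign \cite{KuS,Ta}. We shall use the following observation: if $\psi$ solves (\ref{dirac}), then $z^k\psi$ solves, away from $0$, the same equation with the complex potential $(z/\bar z)^kU$, which has the same $L^2$-norm as $U$.

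Let $\cU$ be the space of $U\in L^2(S^2)$ with $U(\zeta z)=U(\bar z)=U(z)$. Let $\cX$ be the space of $\psi\in W^{1,3/2}(S^2)$ with
\be\label{sym}
\psi_1(\zeta z)=\bar\zeta\,\psi_1(z)\,,\qquad\psi_2(\zeta z)=\psi_2(z)\,,\qquad\psi(\bar z)=\overline{\psi(z)}\,,
\ee
and let $\cY$ be the space of $L^{3/2}$-sections having the symmetries of $\db\psi$. The spin bundle has degree $-1$, so $\db:W^{1,q}\to L^q$ is an isomorphism for $1<q<\infty$. Since $\cX\subset L^6$, the map
\[
\cD:\cU\times\cX\to\cY\,,\qquad\cD(U,\psi):=D_U\psi
\]
is smooth. Approximating $U$ by bounded potentials shows that $\psi\mapsto U\psi^\dagger$ is compact from $\cX$ to $\cY$. Hence $D_U$ is Fredholm.

Set $\cM:=\cD^{-1}(0)$. Each $p=(U,\psi)\in\cM$ defines a symmetric map $\bp_p\in W^{1,3}\subset C^0$, normalized by $\bp_p(0)=\vec0$, which depends continuously on $p$. We denote its area measure in $\R^3$ by $\mu_p$, and we put $W(p):=4\int U^2dx$. We call $p$ {\it smooth} if $U$, and hence $\psi$, is smooth. We call $p$ an {\it immersion} if in addition $\psi$ has no zero. Finally, let $I(y):=y/|y|^2$.

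\begin{Lma}\label{liyau}
Let $p\in\cM$ be smooth, with $\psi\not\equiv0$ and $\psi(0)=0$. Then $W(p)\ge4\pi\theta_0$. If $W(p)<4\pi(\theta_0+1)$, then $\psi$ vanishes to order exactly $m$ at $0$, the point $0$ is the only preimage of $\vec0$, and $W(I\circ\bp_p)=W(p)-4\pi\theta_0$.
\end{Lma}
\pf By unique continuation, the zeros of $\psi$ have finite order. By (\ref{dirac}), the leading Taylor term at a zero is holomorphic. At $0$ it is $z^k(c_1,c_2)$ with $k\ge1$, so $\bp_p$ has a branch point of order $2k+1$. By (\ref{sym}), $k$ is congruent to $m$ or to $0$ modulo $m+1$. Hence $k\ge m$, and the claims follow from (F1). \qed

For $\tau\in\R$ such that $\bE_{a,b}+\tau\vec e_3$ omits the origin, define
\be\label{family}
\bp_{a,b,\tau}(z)\,:=\,I\big(\bE_{a,b}(1/\bar z)+\tau\vec e_3\big)\,.
\ee
This symmetric sphere has energy $4\pi\theta_0$, and it is immersed away from $z=0$. We say that a conformal parametrization is {\it normalized} if the disk $\{|z|<1\}$ carries half of the area. This is achieved by a unique dilation of $z$.

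Fix a normalized member $\bp_*=\bp_{a_*,b_*,\tau_*}$ of the family (\ref{family}). By Lemma \ref{model}, it is represented by a point $p_*=(U_*,\psi_*)\in\cM$, and near $z=0$,
\be\label{asym}
\psi_*=(c\,z^m,0)+O(|z|^{2m})\,,\qquad U_*=c'\,|z|^{m-1}\cos\big((m+1)\arg z\big)+O(|z|^{2m})\,,
\ee
with $c,c'\neq0$. In particular, $U_*$ is bounded, whereas $U_*/|\psi_*|$ is not.

\subsection{The branching parameter}

The value $\psi(0)$ is not defined on $\cX$, so we construct a substitute. Let $\eps_1$ be the constant of Lemma \ref{cauchy}. Fix $r>0$ with $\|U_*\|_{L^2(D_{2r})}<\eps_1/2$, and a radial cut-off function $\vartheta\in C^\infty_c(D_{2r})$ equal to $1$ on $D_r$. For $(U,\psi)\in\cU\times\cX$ near $p_*$, put $U':=U\,1_{D_{2r}}$, and let $\xi\in L^6(\C)$ be the unique solution of
\be\label{xi}
\db\xi-\frac{\bar z}{z}\,U'\xi^\dagger\,=\,\frac1z\,\psi\,\db\vartheta\,.
\ee
Outside $D_{2r}$, the function $z\xi$ is holomorphic and has a limit at infinity. By uniqueness, $z\xi$ has the symmetries (\ref{sym}). Its limit is therefore of the form
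\[
\lim_{z\to\infty}z\,\xi(z)\,=\,\big(0,\beta(U,\psi)\big)\,,\qquad\beta(U,\psi)\in\R\,.
\]
This limit equals $\frac1\pi\int\db\xi\,dx$. Hence $\beta$ is a smooth function near $p_*$.

\begin{Lma}\label{beta}
(i) For $p=(U,\psi)\in\cM$ near $p_*$, we have $\beta(p)=0$ if and only if $\psi/z\in L^6(D_r)$. In particular $\beta(p_*)=0$, and for smooth $p$, we have $\beta(p)=0$ if and only if $\psi(0)=0$.

(ii) For $v=(\dot U,\dot\psi)\in\ker d\cD(p_*)$, we have $d\beta(p_*)v=0$ if and only if $\dot\psi/z\in L^6(D_r)$.
\end{Lma}
\pf Both $z\xi$ and $\vartheta\psi$ solve $D_{U'}(\cdot)=\psi\,\db\vartheta$ on $\C$. If $\beta=0$, their difference is $O(1/|z|)$ at infinity. It lies in $L^6(\C)$, so it vanishes by Lemma \ref{cauchy}. Thus $\vartheta\psi/z=\xi\in L^6$. Conversely, if $\vartheta\psi/z\in L^6$, it solves (\ref{xi}) off the origin, and hence across it. It then equals $\xi$, so $\xi$ has compact support and $\beta=0$.

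For (ii), let $\dot\xi\in L^6$ be the derivative of $\xi$ along $v$. At $p_*$ we have $z\xi=\vartheta\psi_*$. Therefore both $z\dot\xi$ and $\vartheta\dot\psi$ solve
\[
D_{U_*'}(\cdot)\,=\,\dot U\,\vartheta\psi_*^\dagger+\dot\psi\,\db\vartheta\,,
\]
and the same argument applies. \qed

The next lemma is the only place where the pole of the mean curvature enters.

\begin{Lma}\label{onto}
The differential $\Lambda:=(d\cD,d\beta)(p_*):\cU\times\cX\to\cY\times\R$ is onto, and $dW(p_*)$ does not vanish on $\ker d\cD(p_*)$.
\end{Lma}
\pf We write linear functionals on $\cY$, and on its $L^4$-analogue, in the form $\langle\varphi,g\rangle=\Re\int(\varphi_1g_1+\varphi_2g_2)\,dx$. After averaging over the symmetry group, we may assume that
\be\label{dualsym}
\varphi_1(\zeta z)=\varphi_1(z)\,,\qquad\varphi_2(\zeta z)=\bar\zeta\,\varphi_2(z)\,,\qquad\varphi(\bar z)=\overline{\varphi(z)}\,.
\ee
Identities tested against symmetric objects then hold against all test objects. An integration by parts gives
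\be\label{adj}
\big\langle\varphi,\,d\cD(p_*)(\dot U,\dot\psi)\big\rangle\,=\,-\,\langle\dot\psi,D_{U_*}\varphi\rangle-\int\dot U\,P(\varphi)\,dx\,,
\ee
where $P(\varphi):=\Re\big(\varphi_1\overline{\psi_{*2}}-\varphi_2\overline{\psi_{*1}}\big)$.

Consider the map
\[
(\dot U,\dot\psi)\,\longmapsto\,\big(d\cD(p_*)(\dot U,\dot\psi)\,,\,\dot\psi_2(0)\big)
\]
from the symmetric elements of $L^4\times W^{1,4}$ to those of $L^4\times\R$. Its range is closed, because $U_*$ is bounded and $D_{U_*}:W^{1,4}\to L^4$ is Fredholm. Suppose that $(\varphi,t)\in L^{4/3}\times\R$ annihilates the range. By (\ref{adj}), $P(\varphi)=0$, and $D_{U_*}\varphi=0$ on $S^2\setminus\{0\}$. Lemma \ref{dual} gives $\varphi=0$, and then $t=0$. So this map is onto.

It follows that the range of $d\cD(p_*)$ is dense in $\cY$. Being closed, it is all of $\cY$. It also follows that $\ker d\cD(p_*)$ contains a vector $v$ for which $\dot\psi$ is continuous and $\dot\psi(0)\ne0$. By Lemma \ref{beta}-(ii), $d\beta(p_*)v\ne0$. Hence $\Lambda$ is onto.

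Suppose now that $dW(p_*)$ vanishes on $\ker d\cD(p_*)$. Then $dW(p_*)=\langle\varphi,d\cD(p_*)\,\cdot\rangle$ for some $\varphi\in L^3$. By (\ref{adj}),
\[
D_{U_*}\varphi=0\quad\text{on }S^2\,,\qquad 8\,U_*=-P(\varphi)\,.
\]
The first equation gives $\varphi\in W^{1,3}\subset L^\infty$. The second one then gives $|U_*|\lesssim|\psi_*|$, which contradicts (\ref{asym}). \qed

\subsection{The energy near the inverted Enneper surface}

\begin{Prop}\label{key}
After replacing $\beta$ by $-\beta$ if necessary, there exist $\kappa>0$ and a neighborhood $\mathcal N$ of $p_*$ with the following properties.
\begin{itemize}
\item[(i)] If $p\in\cM\cap\mathcal N$ is smooth and $\beta(p)\ge0$, there is a smooth $p'=(U',\psi')\in\cM$ with $\psi'(0)=0$, with $\|p-p'\|\lesssim\beta(p)$, and with
\[
W(p)\,\ge\,W(p')+\kappa\,\beta(p)\,\ge\,4\pi\theta_0+\kappa\,\beta(p)\,.
\]
\item[(ii)] If $p\in\cM\cap\mathcal N$ is an immersion, then $\|\cW\|_{L^2(\dv)}\ge\kappa$.
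\item[(iii)] The point $p_*$ is a limit of immersions with $\beta>0$.
\end{itemize}
\end{Prop}
\pf The restriction of $\Lambda$ to $\{0\}\times\cX$ is Fredholm, $\Lambda$ is onto, and smooth potentials are dense in $\cU$. So there is a finite-dimensional space $\cU_1\subset\cU$ of smooth potentials, and a closed subspace $N\subset\cU_1\times\cX$, such that $\Lambda|_N$ is an isomorphism. By the implicit function theorem, for $p\in\cU\times\cX$ near $p_*$ and $s$ near $0$, there is a unique point $\Gamma(p,s)\in p+N$ near $p_*$ with
\[
\Gamma(p,s)\in\cM\,,\qquad\beta\big(\Gamma(p,s)\big)=s\,.
\]
The map $\Gamma$ is smooth, and $\Gamma(p,\beta(p))=p$ for $p\in\cM$. If the potential of $p$ is smooth, then $\Gamma(p,s)$ is smooth. In that case, by elliptic regularity, it depends smoothly on $s$ in every $C^k$-norm.

Put $F(p,s):=W(\Gamma(p,s))$. By Lemmas \ref{liyau} and \ref{beta}, $F(p,0)\ge4\pi\theta_0$ whenever the potential of $p$ is smooth. By density, this holds for all $p$ near $p_*$. Since $F(p_*,0)=4\pi\theta_0$, we obtain $d_pF(p_*,0)=0$. For $v\in\ker d\cD(p_*)$, the differential of $\Gamma$ maps $(v,d\beta(v))$ to $v$. Hence
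\[
dW(p_*)\,v\,=\,\partial_sF(p_*,0)\;d\beta(p_*)\,v\,.
\]
By Lemma \ref{onto}, $\partial_sF(p_*,0)\neq0$. We choose the sign of $\beta$ so that it is positive. Then $\partial_sF\ge\kappa_1>0$ near $(p_*,0)$, and (i) follows with $p':=\Gamma(p,0)$.

For (ii), let $(\dot U,\dot\psi):=\partial_s\Gamma(p,\beta(p))$, and let $\bV:=\partial_s\bp_{\Gamma(p,s)}$ at $s=\beta(p)$. By (\ref{rep}) and the Sobolev inequality,
\[
\|\bV\|_{L^\infty}\,\lesssim\,\|\psi\|_{L^6}\|\dot\psi\|_{L^6}\,\lesssim\,1\,.
\]
The area is bounded on $\mathcal N$. The first variation formula thus gives
\[
\kappa_1\,\le\,\partial_sF\,=\,\int\cW\;\bV\cdot\bn\dv\,\lesssim\,\|\cW\|_{L^2}\,.
\]

For (iii), write $\Gamma(p_*,s)=(U_s,\psi_s)$. The curve $s\mapsto U_s$ is $C^1$ in $L^\infty$. By (\ref{dirac}), the curve $s\mapsto\psi_s$ is then $C^1$ in $W^{1,q}$ for every $q<\infty$. In particular,
\[
\psi_s\,=\,\psi_*+s\,\dot\psi+o(s)\qquad\text{uniformly on }S^2\,.
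\]
If $\dot\psi(0)$ were zero, then $\dot\psi/z$ would lie in $L^6(D_r)$. This contradicts Lemma \ref{beta}-(ii), because $\frac{d}{ds}\beta=1$. By (\ref{sym}), we deduce $\dot\psi_2(0)\ne0$.

Let $s>0$ be small and let $C_1$ be a large fixed constant. Where $|z|^m\ge C_1s$, we have $|\psi_*|>|\psi_s-\psi_*|$ by (\ref{asym}). Where $|z|^m\le C_1s$, we have $\psi_{*2}=O(s^2)$, so the second component of $\psi_s$ is $s\,\dot\psi_2(0)+o(s)$. Hence $\psi_s$ has no zero. Finally, take a smooth $\tilde U\in\cU$ close to $U_*$ in $L^4$. The point $\Gamma((\tilde U,\psi_*),s)$ is smooth, and by (\ref{dirac}) its spinor is close to $\psi_s$ in $W^{1,12/5}\subset C^0$. It is therefore an immersion, with $\beta=s$. \qed

We also need to know the almost minimizing branched spheres.

\begin{Lma}\label{compact}
There is $\varrho_0>0$ with the following property. Let $p_k\in\cM$ be smooth, with $\|p_k-p_*\|\le2\varrho_0$, with $\psi_k(0)=0$, and with $W(p_k)\to4\pi\theta_0$. Then a subsequence converges in $\cU\times\cX$ to a point representing a map of the family (\ref{family}).
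\end{Lma}
\pf Write $\bp_k:=\bp_{p_k}$. By Lemma \ref{liyau}, for large $k$ the map $\bY_k(w):=I(\bp_k(1/\bar w))$ is defined on all of $\C$, and $W(\bY_k)\to0$. Inversions act on spinors through smooth invertible matrices. So $\bY_k$ is represented by a smooth pair $(\tilde U_k,s_k)$ on $\C$, with
\[
\|\tilde U_k\|_{L^2(\C)}\to0\,,\qquad|s_k(w)|=\frac{|z|\,|\psi_k(z)|}{|\bp_k(z)|}\quad(z=1/\bar w)\,.
\]
For each $k$, this gives $s_k=O(|w|^m)$ at infinity. If $\varrho_0$ is small, then on $D_2$ the maps $\bY_k$ are uniformly close to $\bE_{a_*,b_*}+\tau_*\vec e_3$, and $s_k$ is bounded in $L^6(D_2)$.

Let $\vartheta_1\in C^\infty_c(D_2)$ equal $1$ on $D_1$. The function $(1-\vartheta_1)w^{-m-1}s_k$ lies in $L^6(\C)$. It solves a Dirac equation with potential $(\bar w/w)^{m+1}\tilde U_k$ and with a right-hand side bounded in $L^{3/2}$. By Lemma \ref{cauchy}, it is bounded in $L^6(\C)$. Hence $\db s_k\to0$ in $L^{3/2}_{loc}$, and a subsequence of $s_k$ converges in $L^6_{loc}$ to an entire pair $s=(s^1,s^2)$. Since $w^{-m-1}s$ is in $L^6$ near infinity, $s$ is a polynomial of degree at most $m$.

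Accordingly, $\bY_k$ converges locally uniformly to a symmetric harmonic map $\bY$. The symmetry and (\ref{rep}) give
\[
(s^1)^2=B_1w^{2m}+B_1'w^{m-1}\,,\qquad(s^2)^2=B_2+B_2'w^{m+1}\,,
\]
with real coefficients, and with $B_1,B_2$ close to $a_*^2,b_*^2$. A square has no simple zero, so $B_1'=B_2'=0$. Thus $\bY=\bE_{a,b}+\tau\vec e_3$, with $(a,b,\tau)$ close to $(a_*,b_*,\tau_*)$.

Along a further subsequence, $p_k\rightharpoonup p_\infty=(U_\infty,\psi_\infty)$ weakly, and $\psi_k\to\psi_\infty$ in $L^4$. So $p_\infty\in\cM$, and $p_\infty$ represents $\bp_{a,b,\tau}$. Then $W(p_\infty)=4\pi\theta_0=\lim W(p_k)$, whence $U_k\to U_\infty$ strongly in $L^2$. Finally,
\[
\db(\psi_k-\psi_\infty)\,=\,(U_k-U_\infty)\psi_k^\dagger+U_\infty(\psi_k-\psi_\infty)^\dagger
\]
tends to zero in $L^{3/2}$, because multiplication by $U_\infty$ is compact. \qed

We decrease $\varrho_0$ so that the ball of radius $2\varrho_0$ about $p_*$ lies in $\mathcal N$ and does not contain $(U_*,-\psi_*)$.

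\subsection{Finiteness of the maximal time}

A symmetric immersion of $S^2$ has a unique normalized conformal reparametrization by an orientation-preserving diffeomorphism which fixes $0$ and $\infty$ and commutes with the symmetries.\footnote{Take the uniformizing map fixing $0,1,\infty$, and compose it with a dilation. It conjugates the rotation and the reflection to themselves.} This reparametrization depends continuously on the immersion in $C^\infty$. Its spinor satisfies the relations (\ref{sym}) up to signs, and these signs are locally constant.

For $\sigma>0$, let $\mathcal O_\sigma$ be the set of symmetric immersions whose normalized reparametrization equals $\bp_p$, up to a translation, for some $p\in\cM$ with
\[
\|p-p_*\|<\sigma\qquad\text{and}\qquad\beta(p)>0\,.
\]
This set is open. It is non-empty by Proposition \ref{key}-(iii). Indeed, an immersion close to $p_*$ is normalized by a dilation close to the identity, and by Lemma \ref{beta}, the function $\beta$ cannot change sign along a path of immersions. A flow starting in $\mathcal O_\sigma$ gives a continuous path of immersions $p(t)\in\cM$, for $0\le t<T$.

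\begin{Prop}\label{trap}
For every $\varrho\in(0,\varrho_0]$ there is $\sigma>0$ such that every flow starting in $\mathcal O_\sigma$ satisfies
\[
\|p(t)-p_*\|<\varrho\quad\text{for all }t<T\,,\qquad T\,\le\,\kappa^{-2}\big(W(\bp_0)-4\pi\theta_0\big)\,.
\]
\end{Prop}
\pf Put $e_0:=W(\bp_0)-4\pi\theta_0$, and suppose that $\|p(t)-p_*\|\le\varrho$ on $[0,t_1]$. Since $p(t)$ is an immersion, $\beta(p(t))$ does not vanish, so it stays positive. Proposition \ref{key} gives
\be\label{est}
\kappa\,\beta(p(t))\,\le\,W(p(t))-4\pi\theta_0\,\le\,e_0\,,\qquad\kappa^2t_1\,\le\,\kappa\int_0^{t_1}\|\cW\|_{L^2}\,dt\,\le\,\int_0^{t_1}\|\cW\|^2_{L^2}\,dt\,\le\,e_0\,.
\ee
The bound on $T$ thus follows from the first assertion. Moreover, for $\phi\in C^1(\R^3)$,
\be\label{meas}
\Big|\frac{d}{dt}\int\phi(\bp_t)\dv\Big|\,=\,\Big|\int\big(\nabla\phi\cdot\bn-2H\phi\big)\,\cW\dv\Big|\,\lesssim\,\|\phi\|_{C^1}\|\cW\|_{L^2}\,.
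\ee

Suppose that the first assertion fails. Then there are flows with $p_k(0)\to p_*$, and first times $t_k$ at which $p_k:=p_k(t_k)$ satisfies $\|p_k-p_*\|=\varrho$. By (\ref{est}), $\beta(p_k)\to0$ and $W(p_k)\to4\pi\theta_0$. We apply Lemma \ref{compact} to the points $p_k'$ given by Proposition \ref{key}-(i). Along a subsequence, $p_k\to p_\infty$, where $p_\infty$ represents a normalized map $\bp_{a,b,\tau}$, and $\|p_\infty-p_*\|=\varrho$.

By (\ref{est}) and (\ref{meas}), the change of the area measure between times $0$ and $t_k$ tends to zero. Hence $\mu_{p_\infty}$ is a vertical translate of $\mu_{p_*}$. Lemma \ref{model}-(ii) gives $\bp_{a,b,\tau}=\bp_*$. Thus $p_\infty=p_*$, which is a contradiction. \qed

This proves Theorem \ref{Th1}-(i). The bounds on $W(\bp_0)$ follow from Proposition \ref{key}-(i) and from the continuity of $W$. By (\ref{est}) and (\ref{meas}), the area measures converge as $t\nearrow T$.

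\subsection{The branch point}

For an immersion $p\in\cM$, consider the measure $\nu:=|A|^2\dv$ on $S^2$. Its total mass is $4W-8\pi>4\pi m$. Let $\eps=\eps(p)$ be the least radius with $\nu(D_\eps)=4\pi m$. Below, $d$ denotes the distance of the round metric $|dz|/(1+|z|^2)$.

\begin{Lma}\label{distr}
For every $\delta>0$ there is $\varrho\in(0,\varrho_0]$ such that every immersion $p\in\cM$ with $\|p-p_*\|<\varrho$ satisfies:
\begin{itemize}
\item[(a)] $\int_{D_\varrho}H^2\dv<\delta$, and $\,|\nu(D_\rho)-8\pi m|<\delta$ whenever $\eps/\varrho\le\rho\le\varrho$\,;
\item[(b)] for every $x\in S^2$, the disk of center $x$ and radius $\varrho\max\{d(x,0),\eps\}$ has $\nu$-measure less than $\delta$.
\end{itemize}
\end{Lma}
\pf Let $p_k\to p_*$ be immersions. It suffices to prove (a) and (b) for a subsequence, with any given radii $\varrho_k\to0$. Since $U_k\to U_*$ in $L^2$, the densities $H_k^2\dv_k$ converge in $L^1$. This gives the first part of (a).

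Let $\lambda_k$ be the conformal factor with respect to the round metric. By the Liouville equation, $\Delta\lambda_k$ is bounded in $L^1$. By Green's formula, $\nabla\lambda_k$ is bounded in $L^{2,\infty}$. As $\psi_k\to\psi_*$ in $L^6$, we deduce $\lambda_k\to\lambda_*$ in $L^1$. Taking Laplacians and using (\ref{asym}), we find $K_k\dv_k\rightharpoonup K_*\dv_*-4\pi m\,\delta_0$. Since $|A|^2=4H^2-2K$,
\be\label{outer}
\nu_k\,\rightharpoonup\,\nu_*+8\pi m\,\delta_0\,,
\ee
where $\nu_*$ has no atom. In particular, $\eps_k:=\eps(p_k)\to0$.

Set $\hat\psi_k(z):=c_k\psi_k(\eps_kz)$, where $c_k>0$ is chosen so that $\hat\lambda_k:=\log|\hat\psi_k|^2$ has mean zero on $D_1$. The corresponding potentials $\hat U_k$ tend to zero in $L^2_{loc}(\C)$. The $L^{2,\infty}$-bound is scale invariant, so $\hat\lambda_k$ is bounded in $W^{1,1}_{loc}(\C)$. Moreover, $K\le H^2$ gives $-\Delta\hat\lambda_k\le4\hat U_k^2$. On each disk, $\hat\lambda_k$ is therefore the sum of a subharmonic function, bounded in $L^1$, and of a function with zero boundary values whose Laplacian tends to zero in $L^1$. By the Brezis-Merle inequality \cite{BM}, $\hat\psi_k$ is bounded in $L^6_{loc}$.

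It follows that $\db\hat\psi_k\to0$ in $L^{3/2}_{loc}$. A subsequence of $\hat\psi_k$ converges to an entire pair $\hat\psi$, and $\hat\lambda_k\to\hat\lambda:=\log|\hat\psi|^2$ in $L^1_{loc}$. In particular, $\hat\psi\not\equiv0$. The function $\hat\lambda$ is subharmonic with gradient in $L^{2,\infty}(\C)$, so it grows at most logarithmically. Hence $\hat\psi$ is a polynomial.

The rescaled measures $\hat\nu_k$ converge to $\hat\nu:=2\Delta\hat\lambda$, whose mass is $8\pi\deg\hat\psi$. By (\ref{outer}), $\deg\hat\psi\le m$. By (\ref{sym}), $\hat\psi=(az^m,b)$. The choice of $\eps_k$ gives
\[
\hat\nu(D_1)\,\le\,4\pi m\,\le\,\hat\nu(\overline{D_1})\,,
\]
which excludes both $a=0$ and $b=0$. So $\hat\nu$ has no atom and has mass $8\pi m$.

Together with (\ref{outer}), this shows that $\nu_k(D_{\rho_k})\to8\pi m$ whenever $\rho_k\to0$ and $\rho_k/\eps_k\to\infty$. This proves (a). For (b), consider centers $x_k$. If $d(x_k,0)$ stays away from zero, we use that $\nu_*$ has no atom. If $d(x_k,0)=O(\eps_k)$, we use that $\hat\nu$ has no atom. In the remaining case $\eps_k\ll d(x_k,0)\ll1$, the disk lies in an annulus whose measure tends to zero. \qed

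Let $\eps_0$ be the constant of (F4) and (F5). We fix
\[
\delta\,<\,\min\big\{1/10\,,\,\eps_1^2\,,\,\eps_0/(2\theta_0)\big\}\,,
\]
then $\varrho$ from Lemma \ref{distr}, and then $\sigma$ from Proposition \ref{trap}. We take $\sigma$ so small that $W<4\pi\theta_0+\min\{\eta,1\}$ on $\mathcal O_\sigma$. The set $\mathcal O_\sigma$ is the open set of Theorem \ref{Th1}.

\medskip
\noindent\textbf{Proof of Theorem \ref{Th1}-(ii).} Let $t_j\nearrow T$, put $p_j:=p(t_j)$ and $\eps_j:=\eps(p_j)$, and let $\bp_j$ be the normalized reparametrization of $\bp_{t_j}$. The maps $\bp_j-\bp_j(0)$ are bounded in $W^{1,3}$, and the area measures converge. Along a subsequence, $\psi_j$ converges in $L^4$, and $\bp_j$ converges uniformly to a map $\bp_T$.

As in the last proof, $\nabla\lambda_j$ is bounded in $L^{2,\infty}$. Since $\psi_j$ is close to $\psi_*$ in $L^6$, the means of $\lambda_j$ are bounded as well. By Lemma \ref{distr}-(b) and (F2), $\lambda_j$ is locally bounded in $L^\infty\cap W^{1,2}$ on $S^2\setminus\{0\}$. Since $|\nabla^2\bp|^2\lesssim e^{2\lambda}(|\nabla\lambda|^2+|\nabla\bn|^2)$, the maps $\bp_j$ converge weakly in $W^{2,2}_{loc}(S^2\setminus\{0\})$. The limit $\bp_T$ is a conformal immersion there, with finite area and finite total curvature.

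We claim that $\eps_j\to0$. If not, we may assume $\eps_j\ge\bar\eps>0$. Then every disk of radius $\varrho\bar\eps$ has $\nu_j$-measure less than $\delta$, and the above bounds hold on all of $S^2$. So $\bp_T$ is a $W^{2,2}$ conformal immersion of $S^2$ with $W(\bp_T)<4\pi(\theta_0+1)$. By (F1), each point of $\R^3$ has at most $\theta_0$ preimages. By uniform convergence and compactness, there is $\rho>0$ such that, for large $j$, the preimage under $\bp_j$ of any ball of radius $\rho$ is covered by $\theta_0$ disks of radius $\varrho\bar\eps$. Its $\nu_j$-measure is then less than $\eps_0$. By (F4), $T\ge t_j+c\rho^4$ for all large $j$, which is absurd. The claim follows.

By (F3), $\bp_T$ has at $0$ some order $\theta\ge1$. As $\lambda_j\to\lambda_T$ in $L^1$, the Liouville equation gives
\[
K_j\dv_j\,\rightharpoonup\,K_T\dv_T-2\pi(\theta-1)\,\delta_0\,.
\]
We test this with cut-off functions concentrating at $0$. Since $\eps_j\to0$ and $2K=4H^2-|A|^2$, Lemma \ref{distr}-(a) yields
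\[
|2\pi(\theta-1)-4\pi m|\,\le\,3\delta\,<\,2\pi\,.
\]
Hence $\theta=2m+1=\theta_0$. \qed

\subsection{The singularity model}

\noindent\textbf{Proof of Proposition \ref{Th2}.} Consider a blow-up with times $t_j$ and scales $r_j$, and let $S$ be a non-flat component. We keep the notation of the last proof, so that $\eps_j\to0$. Let $\ell_j$ be $\eps_j$ times the exponential of the mean of $\lambda_j$ over $D_{\eps_j}$, and set
\[
\hat\Phi_j(z)\,:=\,\ell_j^{-1}\big(\bp_j(\eps_jz)-\bp_j(0)\big)\,.
\]
By Lemma \ref{distr}-(b) and (F2), the conformal factors of $\hat\Phi_j$ are locally bounded on $\C$.

\medskip
{\it Step 1: the scales $r_j$ and $\ell_j$ are comparable.} By (F5), $S$ contains a compact connected domain on which $\int|A|^2>\eps_0/2>2\delta$. It corresponds to connected sets $S_j\subset S^2$ of intrinsic diameter $O(r_j)$, with $\nu_j(S_j)>2\delta$. Such a set cannot lie in one of the disks of Lemma \ref{distr}-(b). Since $\lambda_j$ is bounded on $\{|z|\ge\varrho/2\}$ and $r_j\to0$, it follows that $S_j\subset D_\varrho$ for large $j$. By Lemma \ref{distr}-(a), the annulus $D_\varrho\setminus D_{\eps_j/\varrho}$ has measure less than $2\delta$. So $S_j$ meets the disk $D_{\eps_j/\varrho}$, whose intrinsic diameter is $O(\ell_j)$.

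If $r_j/\ell_j\to0$ along a subsequence, then $S_j$ lies in one of the disks of (b), which is impossible. If $\ell_j/r_j\to0$ along a subsequence, then the smooth convergence at scale $r_j$ gives $\nu_j(D_{\eps_j/\varrho})\to0$, which contradicts (a). Hence $r_j\simeq\ell_j$.

A subsequence of $\hat\Phi_j$ therefore converges smoothly on compact sets to a conformal Willmore immersion $\hat\Phi:\C\to\R^3$. Up to a similarity, it parametrizes an open subset of $S$. We denote its data by $(U,\psi)$ and $\lambda$. They are symmetric, $\nabla\lambda\in L^{2,\infty}(\C)$, and by Lemma \ref{distr}-(a),
\be\label{bubble}
\|U\|_{L^2(\C)}\le\eps_1\,,\qquad\Big|\int_{D_R}|A|^2\dv-8\pi m\Big|\le\delta\,,\qquad\int_{D_R}K\dv\le-4\pi m+3\delta
\ee
for all $R\ge1/\varrho$.

\medskip
{\it Step 2: $\hat\Phi$ is minimal.} Let $\log L(R)$ be the mean of $\lambda$ on $\partial D_R$. By (\ref{bubble}), for large $R$,
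\[
R\,\frac{d}{dR}\log L\,=\,-\frac1{2\pi}\int_{D_R}K\dv\,\ge\,1\,.
\]
So $L$ is eventually increasing and tends to infinity. The total curvature of the annulus $D_{4R}\setminus D_{R/4}$ tends to zero. By (F2) and (F6), on $\partial D_R$ we have
\[
e^\lambda\simeq L\,,\qquad|\nabla\bn|+|U|\lesssim\frac1R\,,\qquad|H|\lesssim\frac1{RL}\,,\qquad|\nabla H|\lesssim\frac1{R^2L}\,.
\]

Let $\dot U\in C_c^\infty(\C,\R)$ be arbitrary. Lemma \ref{cauchy} provides $\dot\psi\in L^6(\C)$ with $D_U\dot\psi=\dot U\psi^\dagger$. It is smooth, and it is bounded by interior estimates on dyadic annuli. Linearizing (\ref{rep}) in the direction $\dot\psi$ defines a vector field $\bV$, along which the first variation of $H^2\dv$ is $8U\dot U\,dx$. On $\partial D_R$,
\[
|\nabla\bV|\lesssim L^{1/2}\,,\qquad|\bV|\lesssim RL^{1/2}\,.
\]
Put $f:=\bV\cdot\bn$. Since $\cW=0$, the first variation on $D_R$ reduces to its boundary term:
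\[
8\int_{D_R}U\dot U\,dx\,=\,\int_{\partial D_R}\big(H\,\partial_rf-f\,\partial_rH+H^2\,\bV\cdot\partial_r\hat\Phi\big)\,|dz|\,=\,O\big(L^{-1/2}\big)\,.
\]
Letting $R\to\infty$ gives $\int U\dot U\,dx=0$. Hence $U=0$.

\medskip
Thus $\psi$ is entire. As in the proof of Lemma \ref{distr}, it is a polynomial, and its degree is $m$ by (\ref{bubble}). Since it is symmetric and has no zero, $\psi=(az^m,b)$ with $a,b$ real and non-zero. So $\hat\Phi$ is Enneper's surface, up to a reflection. Being complete, it parametrizes all of $S$. \qed

\appendix
\section{Appendix}

\subsection{Notational Conventions}

We write $D_r:=\{|z|<r\}$, $\partial:=\partial_z$ and $\db:=\partial_{\bar z}$, and $dx$ is the Lebesgue measure of a conformal chart. Norms on $S^2$ refer to the round metric, and $\|\cdot\|$ without subscript is the norm of $\cU\times\cX$. The constants implicit in $\lesssim$ and $\simeq$ may depend on $m$ and on $\bp_*$. In Step 2 above, they may also depend on $\hat\Phi$ and $\dot U$.

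\subsection{Miscellaneous Facts}

\subsubsection{Results quoted from the literature}

\begin{itemize}
\item[(F1)] (\cite{LY}; \cite{KL}, Section 3.) Let $\bp$ be a possibly branched $W^{2,2}$ conformal immersion of $S^2$, and let $\Theta$ be the number of preimages of a point $y$, counted with their orders. Then $W(\bp)\ge4\pi\Theta$. More precisely, $W(I(\bp-y))=W(\bp)-4\pi\Theta$.
\item[(F2)] (\cite{MS}; \cite{He}, Chapter 5.) For a conformal immersion of a disk with $\int|A|^2\dv\le1$, the function $\lambda$ is the sum of a harmonic function and a function $v$ with $\|v\|_{L^\infty}+\|\nabla v\|_{L^2}\le C$.
\item[(F3)] (\cite{KL}, Theorem 3.1.) Consider a $W^{2,2}_{loc}$ conformal immersion of a punctured disk, with locally bounded conformal factor, finite area and $\int|A|^2\dv<\infty$. There is an integer $\theta\ge1$ such that $\lambda-(\theta-1)\log|z|$ is bounded near $0$, and $-\Delta\lambda=Ke^{2\lambda}-2\pi(\theta-1)\delta_0$.
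\item[(F4)] (\cite{KS2}, Theorem 1.2.) There are $\eps_0,c>0$ such that, if the preimage of every ball of radius $\rho$ carries $\int|A|^2\dv\le\eps_0$, then the flow exists smoothly for a further time $c\rho^4$.
\item[(F5)] (\cite{KS1}, Section 4 and Theorem 2.7.) A {\it blow-up} at a finite maximal time $T$ is a proper Willmore immersion which is the smooth limit, on compact sets and after reparametrization, of $r_j^{-1}(\bp_{t_j}-y_j)$, where $t_j\nearrow T$ and $r_j\to0$. A non-flat blow-up always exists. After decreasing $\eps_0$, every non-flat proper Willmore immersion has $\int|A|^2\dv\ge\eps_0$.
\item[(F6)] (\cite{Ri}, Theorem I.5.) A conformal Willmore immersion of $D_1$ with sufficiently small $\int|A|^2\dv$ and bounded $\|\nabla\lambda\|_{L^{2,\infty}}$ satisfies $|\nabla\bn|+|\nabla^2\bn|\le C$ on $D_{1/2}$.
\end{itemize}

\subsubsection{On inverted Enneper surfaces}

\begin{Lma}\label{model}
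(i) The map $\bp_{a,b,\tau}$ is represented by a point of $\cM$ satisfying (\ref{asym}).

(ii) Two normalized maps of the family (\ref{family}) whose area measures differ by a vertical translation are equal.
\end{Lma}
\pf (i) Put $w=1/\bar z$ and $\bY=\bE_{a,b}+\tau\vec e_3$. From (\ref{enneper}), near $z=0$ the components of $I(\bY)$ are
\[
X=\frac{\theta_0}{a^2}\,z^{\theta_0}\big(1+O(|z|^{2m})\big)\,,\qquad Z=O(|z|^{3m+1})\,.
\]
These are rational functions of $z$ and $\bar z$, and the expansions may be differentiated. By (\ref{rep}), the spinor, which is defined on the simply connected set $S^2\setminus\{0\}$, has the expansion (\ref{asym}) with $c=\theta_0/a$. This leading term also shows that the signs in (\ref{sym}) are the correct ones.

The spinor of $\bE_{a,b}$ is $(aw^m,b)$, and its normal is
\[
\bn_E\,=\,\frac{(2ab\,w^m\,,\,b^2-a^2|w|^{2m})}{a^2|w|^{2m}+b^2}\,.
\]
The mean curvature of the inverse of a minimal surface $\bY$ is $\pm2\,\bY\cdot\bn_E$. As $w\to\infty$,
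\[
\bY\cdot\bn_E\,=\,2ab\,\Big(\frac1{\theta_0}-\frac1{m+1}\Big)\,\Re\,w^{m+1}+O(1)\,.
\]
With (\ref{dict}), this gives the expansion of $U$. Since $U$ and $\psi$ are bounded, (\ref{dirac}) holds across $z=0$.

(ii) The surface $\bE_{a,b}$ meets the vertical axis where $w=0$, and where $w^{2m+2}>0$ and $|w|^{2m}=\theta_0b^2/a^2$. This gives three points, at heights $0$ and $\pm h$, with multiplicities $1$, $m+1$ and $m+1$. Here $h^m$ is a fixed multiple of $b^{\theta_0}/a$. Hence the origin is the only point of the axis at which the area measure of $\bp_{a,b,\tau}$ has density $\theta_0$. The translation in the statement is therefore zero.

Inverting back, the three points on the axis determine $\tau$ and $b^{\theta_0}/a$. A dilation $w\mapsto\rho w$ changes $(a,b)$ into $(\rho^{\theta_0/2}a,\rho^{1/2}b)$. So the two maps differ by a dilation of the variable, which is trivial because both are normalized. \qed

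\subsection{Elliptic results}

\begin{Lma}\label{cauchy}
There is $\eps_1>0$ with the following property. If $q\in L^2(\C,\C)$ satisfies $\|q\|_{L^2}\le\eps_1$, and if $g\in L^{3/2}(\C,\C^2)$, then the equation $\db\xi-q\,\xi^\dagger=g$ has exactly one solution $\xi\in L^6(\C,\C^2)$. It depends smoothly on $(q,g)$, and $\|\xi\|_{L^6}\le C\|g\|_{L^{3/2}}$.
\end{Lma}
\pf Let $\mathcal C$ denote convolution with $1/(\pi z)$. It is bounded from $L^{3/2}$ to $L^6$ by the Hardy-Littlewood-Sobolev inequality. An entire function in $L^6(\C)$ vanishes, so the equation is equivalent to $\xi=\mathcal C(q\,\xi^\dagger+g)$. Since $\|q\,\xi^\dagger\|_{L^{3/2}}\le\eps_1\|\xi\|_{L^6}$, it is solved by a Neumann series. \qed

\begin{Lma}\label{dual}
Let $\varphi\in L^{4/3}(S^2)$ have the symmetries (\ref{dualsym}). Suppose that $D_{U_*}\varphi=0$ on $S^2\setminus\{0\}$ and that $P(\varphi)=0$. Then $\varphi=0$.
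\end{Lma}
\pf We drop the subscript $*$. On $S^2\setminus\{0\}$, where $U$, $\psi$ and $\varphi$ are smooth, consider the quadratic differential
\[
Q\,:=\,\psi_1\partial\varphi_1-\varphi_1\partial\psi_1+\psi_2\partial\varphi_2-\varphi_2\partial\psi_2\,.
\]
The Dirac equations for $\varphi$ and $\psi$ give, with $P=P(\varphi)$,
\[
2\,\partial P\,=\,\overline{\psi_2}\,\partial\varphi_1-\overline{\varphi_2}\,\partial\psi_1-\overline{\psi_1}\,\partial\varphi_2+\overline{\varphi_1}\,\partial\psi_2\,,\qquad\db Q\,=\,2\,(U\partial P-P\,\partial U)\,.
\]
So $Q$ is holomorphic. Interior estimates on dyadic annuli give
\[
|\varphi|+|z||\nabla\varphi|\lesssim|z|^{-3/2}\,,\qquad|\psi|+|z||\nabla\psi|\lesssim|z|^m\,.
\]
Hence $|Q|\lesssim|z|^{m-5/2}$, and $Q$ has at most a simple pole at $0$. A non-zero meromorphic quadratic differential on $S^2$ has at least four poles, counted with order. Thus $Q=0$.

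Since $\psi$ has no zero on $S^2\setminus\{0\}$, there are unique smooth complex functions $\alpha,\gamma$ there with
\[
\varphi\,=\,\big(\alpha\psi_1+\gamma\psi_2\,,\,\bar\alpha\psi_2-\bar\gamma\psi_1\big)\,.
\]
Then $P=|\psi|^2\,\Re\gamma$, so $\bar\gamma=-\gamma$. The conjugates of the Dirac equations for $\varphi$ now read
\[
\overline{\psi_1}\,\partial\bar\alpha=\overline{\psi_2}\,\partial\gamma\,,\qquad\overline{\psi_2}\,\partial\alpha=\overline{\psi_1}\,\partial\gamma\,.
\]
Hence $(\partial\alpha,\partial\bar\alpha,\partial\gamma)=\omega\,\big(\overline{\psi_1}^{\,2},\overline{\psi_2}^{\,2},\overline{\psi_1\psi_2}\big)$ for some function $\omega$, and
\[
Q\,=\,\psi_1^2\,\partial\alpha+\psi_2^2\,\partial\bar\alpha+2\psi_1\psi_2\,\partial\gamma\,=\,\omega\,|\psi|^4\,.
\]
So $\omega=0$, and $\alpha$ and $\gamma$ are constant. By (\ref{sym}) and (\ref{dualsym}), the rotational symmetry forces $\alpha=0$. The reflection then forces $\gamma$ to be real. As $\gamma$ is also imaginary, it vanishes. \qed

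\begin{thebibliography}{99}
\bibitem[BK]{BK} Bauer, M.; Kuwert, E. ``Existence of minimizing Willmore surfaces of prescribed genus.'' Int. Math. Res. Not. (2003), no. 10, 553--576.
\bibitem[BR]{BR} Bernard, Y.; Rivi\`ere, T. ``Asymptotic analysis of branched Willmore surfaces.'' arXiv preprint (2011). Published as ``Singularity removability at branch points for Willmore surfaces.'' Pacific J. Math. 265 (2013), 257--311.
\bibitem[Bl]{Bl} Blatt, S. ``A singular example for the Willmore flow.'' Analysis 29 (2009), 407--430.
\bibitem[BPP]{BPP} Bohle, C.; Peters, G. P.; Pinkall, U. ``Constrained Willmore surfaces.'' Calc. Var. 32 (2008), 263--277.
\bibitem[BM]{BM} Brezis, H.; Merle, F. ``Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions.'' Comm. PDE 16 (1991), 1223--1253.
\bibitem[DMSS]{DMSS} Dall'Acqua, A.; M\"uller, M.; Sch\"atzle, R.; Spener, A. ``The Willmore flow of tori of revolution.'' Anal. PDE 17 (2024).
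\bibitem[He]{He} H\'elein, F. ``Harmonic Maps, Conservation Laws and Moving Frames.'' Cambridge Tracts in Mathematics 150, CUP (2002).
\bibitem[KuS]{KuS} Kusner, R.; Schmitt, N. ``The spinor representation of surfaces in space.'' arXiv:dg-ga/9610005 (1996).
\bibitem[KL]{KL} Kuwert, E.; Li, Y. ``$W^{2,2}$-conformal immersions of a closed Riemann surface into $\R^n$.'' Comm. Anal. Geom. 20 (2012), 313--340.
\bibitem[KS1]{KS1} Kuwert, E.; Sch\"atzle, R. ``The Willmore flow with small initial energy.'' J. Diff. Geom. 57 (2001), 409--441.
\bibitem[KS2]{KS2} Kuwert, E.; Sch\"atzle, R. ``Gradient flow for the Willmore functional.'' Comm. Anal. Geom. 10 (2002), 307--339.
\bibitem[KS3]{KS3} Kuwert, E.; Sch\"atzle, R. ``Removability of point singularities of Willmore surfaces.'' Ann. Math. 160 (2004), 315--357.
\bibitem[LN]{LN} Lamm, T.; Nguyen, H. T. ``Branched Willmore spheres.'' J. Reine Angew. Math. 701 (2015), 169--194.
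\bibitem[LMR]{LMR} Lan, T.; Martino, D.; Rivi\`ere, T. ``The analysis of Willmore surfaces and its generalizations in higher dimensions.'' arXiv:2511.01777 (2025).
\bibitem[LY]{LY} Li, P.; Yau, S.-T. ``A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces.'' Invent. Math. 69 (1982), 269--291.
\bibitem[MBS]{MBS} M\"ader-Baumdicker, E.; Seidel, J. ``The Willmore energy landscape of spheres and avoidable singularities of the Willmore flow.'' arXiv:2506.23359 (2025).
\bibitem[Ma]{Ma} Marque, N. ``Minimal bubbling for Willmore surfaces.'' Int. Math. Res. Not. (2021).
\bibitem[MaS]{MaS} Mayer, U. F.; Simonett, G. ``A numerical scheme for axisymmetric solutions of curvature-driven free boundary problems, with applications to the Willmore flow.'' Interfaces Free Bound. 4 (2002), 89--109.
\bibitem[MR]{MR} Michelat, A.; Rivi\`ere, T. ``Higher regularity of weak limits of Willmore immersions II.'' arXiv:1904.09957 (2019).
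\bibitem[MS]{MS} M\"uller, S.; \v{S}ver\'ak, V. ``On surfaces of finite total curvature.'' J. Diff. Geom. 42 (1995), 229--258.
\bibitem[PR]{PR} Palmurella, F.; Rivi\`ere, T. ``The parametric Willmore flow.'' J. Reine Angew. Math. 811 (2024).
\bibitem[Ri]{Ri} Rivi\`ere, T. ``Analysis aspects of Willmore surfaces.'' Invent. Math. 174 (2008), 1--45.
\bibitem[Sc]{Sc} Schmidt, M. U. ``A proof of the Willmore conjecture.'' arXiv:math/0203224 (2002).
\bibitem[Ta]{Ta} Taimanov, I. A. ``Two-dimensional Dirac operator and the theory of surfaces.'' Russian Math. Surveys 61 (2006), 79--159.
\end{thebibliography}

\end{document}
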